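# The limit law of the value of a random zero-sum game and the convergence rate in the Donoho–Tanner transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the limit law of the value of a zero-sum game whose $N\times N$ payoff matrix has i.i.d. standardized entries with sub-exponential tails. Multiplied by $N$, the value converges to a Gaussian variable with variance $\pi^2/4$ and mean $-2\kappa/3$, where $\kappa$ is the third moment of the entries. Earlier work gave the order of the fluctuations for Gaussian entries. We also prove that, at proportional sparsity, the success probability of basis pursuit depends on the entry distribution only through a term of order $N^{-1/2}$, up to logarithms. This is the rate that Donoho and Tanner inferred from simulations. Both results come from a cumulant expansion for the effect of one random constraint on a convex cone. Its third order terms are handled by adapting an idea of Schnelli and Xu.

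*MSC 2020*: 60B20, 60D05, 60F05, 91A05.

## 1. Introduction and main results

### 1.1. Introduction and previous work

Linear programs with random data are basic models in game theory, signal processing and stochastic geometry. We consider data $(a_{ij})_{i\ge1,\,1\le j\le N}$ consisting of independent real random variables such that, for a fixed $\vartheta>0$,
$$\mathbb Ea_{ij}=0,\qquad \mathbb Ea_{ij}^2=1,\qquad \mathbb P(|a_{ij}|>t)\le\vartheta^{-1}\exp(-t^\vartheta).\tag{1.1}$$
The $i$-th row is denoted by $a_i\in\mathbb R^N$.

Let $A$ be the matrix of the first $M$ rows. The zero-sum game with payoff matrix $A$ has the value
$$\operatorname{val}(A)=\max_x\min_y\,y^{\mathsf T}Ax,$$
where $x$ and $y$ range over probability vectors. Cover [7] computed $\mathbb P(\operatorname{val}(A)>0)$ for continuous symmetric entries. Simulations going back to Faris and Maier [9] suggested fluctuations of order $1/N$ when $M=N$, and Berg and Engel [3] studied the optimal strategies by the replica method. Recently, Cosson and Massoulié [6] proved that the standard deviation has order $1/N$ for Gaussian entries. To our knowledge, the literature contains no limit law for general entries.

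A related problem concerns random equations. For a closed convex cone $\mathcal C\subset\mathbb R^N$, let $\nu(\mathcal C)$ be the least $n$ such that $x=0$ is the only solution in $\mathcal C$ of $a_1\cdot x=\dots=a_n\cdot x=0$. Basis pursuit, which minimizes $\|x\|_1$ subject to $Ax=Ax_0$, has the unique solution $x_0$ exactly when $\nu(\mathcal C)\le M$ for the descent cone of the $\ell^1$ norm at $x_0$.

Let $\Pi$ be the metric projection onto $\mathcal C$ and let $g$ be a standard Gaussian vector. Set
$$\delta=\mathbb E|\Pi g|^2,\qquad \mu=\mathbb E\,\Pi g,\qquad \tau^2=\operatorname{Var}|\Pi g|^2-2\delta .$$
The number $\delta$ is the statistical dimension, and $\tau^2$ is the variance of the conic intrinsic volumes. For Gaussian entries, Amelunxen, Lotz, McCoy and Tropp [1] proved that $\nu=\delta+O(\sqrt\delta)$. Goldstein, Nourdin and Peccati found the shape of the transition. Below, $\Phi$ and $\varphi$ are the standard Gaussian distribution function and density.

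**Theorem 1.1** (Theorem 1.1 in [11] and the Crofton formula). *Suppose that the entries are Gaussian, $\delta\to\infty$ and $\liminf\tau^2/\delta>0$. Then*
$$\sup_t\big|\mathbb P(\nu\le t)-\Phi((t-\delta)/\tau)\big|=O\big((\log\delta)^{-1/2}\big).$$

See [10, 13] for recent work on conic intrinsic volumes, which describe the Gaussian case. For other entries, Bayati, Lelarge and Montanari [2] and Oymak and Tropp [17] showed, under further assumptions, that the location of the transition is universal up to $o(N)$.

Donoho and Tanner [8] had observed much more. In their experiments, the success probabilities of different ensembles nearly agree inside the transition window. The differences are statistically significant, and they fit them by a term of order $N^{-1/2}$. Proving this rate amounts to comparing two ensembles with a precision of about one equation.

### 1.2. Main results and strategy

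**Theorem 1.2** (Limit law for the value). *Let the entries be i.i.d., satisfy (1.1) and have third moment $\kappa$. If $|M-N|\le\sqrt N\log N$, then for $N\ge N_0(\vartheta)$,*
$$\sup_{s\in\mathbb R}\Big|\mathbb P\big(N\operatorname{val}(A)\le s\big)-\Phi\Big(\frac2\pi\Big(s+\frac{2\kappa}3\Big)+\frac{M-N}{\sqrt{2N}}\Big)\Big|\le N^{-1/300}.$$
*In particular, $N\operatorname{val}(A)\Rightarrow\mathcal N(-2\kappa/3,\pi^2/4)$ when $M=N$.*

Thus the limit is not determined by the first two moments of the entries. For equations, the third moment disappears to a much higher precision.

**Theorem 1.3** (Convergence rate for convex cones). *Assume (1.1) and fix $K>0$. Let $\mathcal C\neq\{0\}$ be a closed convex cone with*
$$|\mu|^2\ge(\log N)^{-K}\delta,\qquad \|\mu\|_4^4\le(\log N)^K\delta .\tag{1.2}$$
*Then, for some $C=C(K,\vartheta)$ and all $N\ge N_0(K,\vartheta)$,*
$$\sup_t\big|\mathbb P(\nu\le t)-\Phi((t-\delta)/\tau)\big|\le(\log N)^C\delta^{-1/2}.$$

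Since $\nu$ is an integer and $\tau^2\le2\delta$, this rate is optimal up to the logarithmic factor.

**Corollary 1.4** (The Donoho–Tanner rate). *Assume (1.1) and fix $c>0$. Let $x_0$ have $k$ nonzero coordinates, where $1\le k\le(1-c)N$. For large $N$ and every $M$, the probability that basis pursuit recovers $x_0$ differs from its value for Gaussian entries by at most $(\log N)^Ck^{-1/2}$. The same holds when $x_0\ge0$ and the constraint $x\ge0$ is added.*

For $k\asymp N$ this is the rate in [8], up to logarithms. It covers independent signs and the ternary ensembles of [8]. We do not remove the logarithms, and we do not treat the non-centered or Fourier type ensembles of that paper.

The guiding idea comes from the proof by Schnelli and Xu [18] of a convergence rate to the Tracy–Widom law. They compare ensembles by cumulant expansions, on a scale far below that of the fluctuations. Power counting does not control the third order terms on this scale. However, each such term has an *unmatched* index, one that occurs an odd number of times, and further expansions in this index show that the term is negligible.

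We adapt this idea to the non-smooth function $|\Pi z|^2$, adding one constraint at a time as in the cavity method [19]. The Jacobian of $\Pi$ takes the place of the Green function, and we prove a local law for its trace. If the cone has statistical dimension $m$, the third order terms have size $m^{-1/2}$ per constraint. Summed naively, they fill the whole transition window.

The index of the new row is carried by its Lagrange multiplier $y$, and each third order term comes with the sign of $y$.

- For an equation, $y$ takes both signs and two of the three terms cancel. We rewrite the last one as a change in the law of $z$ and carry it through the following expansions. There the row index appears as a cube with a random sign, so these contributions cancel as well. The remaining error is $m^{-1}$ per constraint.
- For an inequality, $y\ge0$ and all three terms survive. They produce the shift $-2\kappa/3$.

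*Organization of the paper:* Section 2 contains preliminaries. In Section 3 we state the comparison theorem for one constraint, Theorem 3.2, and deduce Theorem 1.2. Theorem 1.3 and Corollary 1.4 are deduced in Section 4. The local law is proved in Section 5, and the cumulant expansion is carried out in Section 6.

*Notations:* A cone is always closed and convex. We write $|x|$ for the Euclidean norm, $\hat x=x/|x|$ and $t_\pm=\max(\pm t,0)$. Put
$$L=(\log N)^{\max(2,\,2/\vartheta,\,K)},\qquad m_*=L^{C_*},$$
with $K=2$ for Theorem 1.2. The constant $C_*$ is large and is chosen last. Inside the proofs, constants $C$ do not depend on it.

**Definition 1.5.** An event holds with high probability (w.h.p.) if its complement has probability $O(N^{-D})$ for every fixed $D$. We write $X\prec Y$ or $X=O_\prec(Y)$ if $|X|\le L^CY$ w.h.p., uniformly in all parameters.

All variables estimated in this way have second moments at most $N^{O(1)}$, and all bounds $Y$ are at least $N^{-O(1)}$. Hence $\prec$ passes to expectations and to conditional expectations.

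## 2. Preliminaries

We first truncate the entries. For an entry $a$, let $\epsilon=\mathbb E[a^2;|a|>L]$. Let $\Omega$ be the union of $\{|a|>L\}$ and an independent event of probability $\epsilon$, so that $\mathbb E[a^2|\Omega]\le2$. On $\Omega$, replace $a$ by a variable with two equally likely values and the same conditional mean and variance.

The new entry is standardized and bounded by $L$, and its third moment has changed by $O(N^{-D})$. The first $3N$ rows are unchanged w.h.p., and later rows play no role. We therefore assume $|a_{ij}|\le L$ from now on. A *row* will mean any random vector with independent standardized entries bounded by $L$.

### 2.1. Projections onto cones

Let $f(z)=|\Pi z|^2$. This function is convex and $\nabla f=2\Pi$. The Jacobian $P$ of $\Pi$ exists almost everywhere, is symmetric, and satisfies $0\le P\le1$. With $\mathcal C^\circ$ the polar cone,
$$f(z)=z\cdot\Pi z=\operatorname{dist}(z,\mathcal C^\circ)^2,\qquad |\Pi z|=\max\{z\cdot x:x\in\mathcal C,\ |x|\le1\}.\tag{2.1}$$
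For $x\in\mathcal C$ we have $x\cdot z\le x\cdot\Pi z$, so $|x-\Pi z|^2\le f(z)-2z\cdot x+|x|^2$. Together with convexity this gives
$$|\Pi z'-\Pi z|^2\le f(z')-f(z)-2(z'-z)\cdot\Pi z\le2(z'-z)\cdot(\Pi z'-\Pi z),\tag{2.2}$$
and, for a subcone $\mathcal C'\subset\mathcal C$,
$$|\mu(\mathcal C)-\mu(\mathcal C')|^2\le\delta(\mathcal C)-\delta(\mathcal C').\tag{2.3}$$

Bounds of the following kind are known; see [11] and the Wiener chaos analysis in [13].

**Lemma 2.1.** *We have $|\mu|^2\le\tau^2\le2|\mu|^2\le2\delta$.*

*Proof.* Let $v_k$ be the squared norm of the $k$-th Hermite component of $f$. Then $v_1=4|\mu|^2$ and $\sum kv_k=\mathbb E|\nabla f|^2=4\delta$. Also
$$\sum k(k-1)v_k=4\mathbb E\operatorname{Tr}P^2\le4\mathbb E\operatorname{Tr}P=4\delta .$$
Hence $\sum_{k\ge3}k(k-2)v_k\le v_1$. It follows that $\tau^2=\frac12v_1-\frac12\sum_{k\ge3}(k-2)v_k$ lies in $[v_1/3,v_1/2]$. ∎

### 2.2. Concentration estimates

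We use the inequalities of Hoeffding and Azuma, Gaussian concentration, and Talagrand's inequality [5]. The last one states that a convex $\lambda$-Lipschitz function of independent variables bounded by $R$ deviates from its mean by more than $t\lambda R$ with probability at most $Ce^{-ct^2}$.

For $\delta\ge1$, Gaussian concentration and $\|x\|_4^4\le\|x\|_\infty^2|x|^2$ give
$$|\Pi g|-\sqrt\delta\prec1,\qquad \|\Pi g-\mu\|_\infty\prec1,\qquad\|\Pi g-\mu\|_4^4\prec\delta .\tag{2.4}$$
We also need two facts from Gaussian calculus [16]. Let $g_s=sg+\sqrt{1-s^2}\,g'$ with $g'$ an independent copy of $g$. For functions $F_1,F_2$ and a vector field $\xi$ in the Gaussian Sobolev space,
$$\operatorname{Cov}(F_1(g),F_2(g))=\int_0^1\mathbb E\,\nabla F_1(g)\cdot\nabla F_2(g_s)\,ds,\tag{2.5}$$
$$\mathbb E(g\cdot\xi-\operatorname{div}\xi)^2\le\mathbb E|\xi|^2+\mathbb E\|\nabla\xi\|_{\rm HS}^2.\tag{2.6}$$

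**Lemma 2.2.** *Let $\delta\ge1$ and let $b$ have independent centered coordinates with $b_j\prec R$. Then $|\Pi b|\prec R\sqrt\delta$. Consequently $b\cdot x\prec R\sqrt\delta\,|x|$, simultaneously for all $x\in\mathcal C$.*

*Proof.* After truncating and recentering, with negligible error, we may assume $|b_j|\le R'=L^CR$. In the convex order, $b_j$ is dominated by $R'$ times a random sign, and hence by $\sqrt{\pi/2}\,R'g_j$. So $\mathbb E|\Pi b|\le2R'\sqrt\delta$. Now apply Talagrand's inequality, and use (2.1) for $b$ and $-b$. ∎

### 2.3. Cumulant expansion formula

Let $\Psi(t)=\mathbb E(Z+t)_-$ for a standard Gaussian variable $Z$. Then
$$\Psi'=\Phi-1,\qquad\Psi''=\varphi,\qquad\int_0^\infty\Psi\,dt=\frac14,\qquad\int_0^\infty t^2\Psi\,dt=\frac18.\tag{2.7}$$

**Lemma 2.3.** *Let $W=\sum X_j$ be a sum of independent centered variables, with variance $\varsigma^2$ and third cumulant $k_3$. Uniformly in $t$,*
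$$\mathbb E(W+t)_-=\varsigma\Psi(t/\varsigma)+\frac{k_3}{6\varsigma^2}\Psi'''(t/\varsigma)+O\Big(\varsigma^{-3}\sum_j\mathbb EX_j^4\Big).$$

*Proof.* Let $\varsigma=1$ and $\epsilon^2=\sum\mathbb EX_j^4$, so that $\sum\mathbb E|X_j|^3\le\epsilon$. We may assume that $\epsilon$ is small. For $|\xi|\le T:=c/\epsilon$,
$$\big|\mathbb Ee^{i\xi W}-e^{-\xi^2/2}\big(1+k_3(i\xi)^3/6\big)\big|\le C\epsilon^2(\xi^4+\xi^6)e^{-\xi^2/4}.$$
For $|\xi|\le c\epsilon^{-1/2}$ this follows by expanding the logarithm. In the remaining range it follows from the standard bound $|\mathbb Ee^{i\xi W}|\le e^{-\xi^2/3}$.

Convolve $w\mapsto(w+t)_-$ with an even Schwartz kernel of mass one and width $1/T$ whose Fourier transform is supported in $[-T,T]$. The Fourier transform of the result is $O(\xi^{-2})$, so the formula holds for it with error $O(\epsilon^2)$.

The convolution changes the function by at most $CT^{-1}(1+T|w+t|)^{-2}$. By the Berry–Esseen theorem, $W$ gives mass $O(\epsilon)$ to each interval of length $1/T$. So does the approximating signed measure. Removing the convolution therefore costs $O(\epsilon^2)$. ∎

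Finally, put $U_t(\alpha,\beta)=\Phi((t-\alpha)/\sqrt\beta)$, and $U_t=0$ for $\beta\le0$. For $\beta>0$ we have $\partial_\beta U_t=\frac12\partial_\alpha^2U_t$ and $|\partial_\alpha^i\partial_\beta^jU_t|\le C_{ij}\beta^{-i/2-j}$. Suppose that $\beta\ge\underline\beta\in[\sqrt{m_*},N]$ and that $\Delta\alpha,\Delta\beta\prec1$ are random increments. Taylor's formula gives
$$\mathbb EU_t(\alpha+\Delta\alpha,\beta+\Delta\beta)-U_t(\alpha,\beta)\prec\frac{|\mathbb E\Delta\alpha|}{\underline\beta^{1/2}}+\frac{|\mathbb E[\Delta\beta+(\Delta\alpha)^2]|}{\underline\beta}+\frac1{\underline\beta^{3/2}}.\tag{2.8}$$

## 3. Proof of Theorem 1.2

### 3.1. The comparison theorem

We will evaluate $f$ on the following nearly Gaussian vectors. Let $w$ be standard Gaussian, let $b_1,\dots,b_q$ with $q\le N$ be rows, and let $(\sigma,c_1,\dots,c_q)$ be a random unit vector, all independent. We call $z=\sigma w+\sum_ic_ib_i$ an *$m$-admissible field* if w.h.p.
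$$\sigma\ge\frac12,\qquad\max_j\Big|\sum_ic_i^3\,\mathbb Eb_{ij}^3\Big|+\sum_ic_i^4\le\frac{L^6}m .\tag{3.1}$$

**Lemma 3.1.** *Let $m=\delta(\mathcal C)\ge m_*/8$. An $m$-admissible field $z$ can be coupled with $g$ so that $f(z)-f(g)\prec1$ and $|\Pi z-\Pi g|\prec1$.*

The proof is in Section 5. Given a row $a$, we consider two kinds of constraint:

- **(E)** $\mathcal C^a=\{x\in\mathcal C:a\cdot x=0\}$. Here we put $\eta=0$, $\omega=1$ and $h(t)=t^2$.
- **(I)** $\mathcal C^a=\{x\in\mathcal C:(a+\eta)\cdot x\ge0\}$ for a deterministic $\eta$ with $|\eta|\le LN^{-1/2}$. Here we put $\omega=\frac12$ and $h(t)=t_-^2$.

Let $f^a$ be the function $f$ of the cone $\mathcal C^a$, and let $\kappa_j=\mathbb Ea_j^3$.

**Theorem 3.2** (Comparison theorem for one constraint). *Let $m=\delta(\mathcal C)\ge m_*/8$, let $(z,g)$ be as in Lemma 3.1, and let $a$ be an independent row.*

*(i) In both cases, $f(z)-f^a(z)\prec1$ and $\operatorname{Var}(f^a(z)|a)-\operatorname{Var}f(z)\prec1$. Moreover,*
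$$f(z)-f^a(z)=\frac{h(a\cdot\Pi g)}m+\mathcal R,\qquad\mathbb E[\mathcal R^2|a]\prec\frac1m .$$

*In (ii) and (iii), assume that $\|\mu\|_4^4\prec m$. Let $F$ be a polynomial of degree at most two with $F'(m)\prec1$ and $F''\prec m^{-1/2}$.*

*(ii) In case (E), let $m'-m\prec\sqrt m$ and let $Y\sim\mathcal N(0,1/m')$ be independent. Put $z'=(z+Ya)/\sqrt{1+Y^2}$. Then $\mathbb EF(f(z'))-\mathbb EF(f(z))\prec m^{-1/2}$, and*
$$\mathbb EF(f^a(z))=\mathbb EF(f(z'))-\mathbb EF'(f(z))-\tfrac12F''+O_\prec(m^{-1}).\tag{3.2}$$

*(iii) In case (I),*
$$\mathbb EF(f^a(g))=\mathbb EF(f(g))-\mathbb E\big[F'(f(g))(\tfrac12+\Gamma)\big]-\tfrac14F''+O_\prec(N^{1/2}m^{-3/2}),\tag{3.3}$$
*where, with $x=\Pi g$,*
$$\Gamma=\sqrt{\frac2{\pi m}}\Big(-\eta\cdot x+\frac1m\sum_j\kappa_j\Big[\frac{g_jx_j^2}2-\frac{(g_j^2-1)x_j}3-\frac{x_j^3}6\Big]\Big).\tag{3.4}$$

Write $\mathcal C_\ell$ for the cone left after the constraints given by $a_1,\dots,a_\ell$, and $\nu$ for the first $\ell$ with $\mathcal C_\ell=\{0\}$. A subscript $\ell$ refers to $\mathcal C_\ell$. We write $\mathbb E_\ell$ for expectation given the first $\ell$ rows, and $\Delta$ for the increment from $\ell$ to $\ell+1$.

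In case (I) we only use subcones of
$$\mathcal K=\Big\{x:0\le x_j\le\frac{L^2}N\sum_ix_i\ \text{ for all }j\Big\}.$$
On $\mathcal K$ we have $\|x\|_\infty\le L^2|x|/\sqrt N$. Hence every subcone of $\mathcal K$ satisfies $\|\mu\|_4^4\le L^4\delta$.

**Lemma 3.3.** *Let $m=\delta(\mathcal C)$, and in case (I) let $\mathcal C\subset\mathcal K$.*

*(a) If $m\ge m_*/2$, then $\delta_\ell=m-\omega\ell+O_\prec(\sqrt m)$ for $\ell\le2m/3$.*

*(b) In general, $\omega\nu-m\prec\sqrt m+m_*$ and $\delta_\ell-(m-\omega\ell)_+\prec\sqrt m+m_*$.*

*Proof.* In case (E), $\mathbb Eh(a\cdot\Pi g)=\delta$. In case (I), the Berry–Esseen theorem and the bound $a\cdot\hat x\prec1$, for fixed $x\in\mathcal K$, give $\mathbb Eh(a\cdot\Pi g)=\delta(\frac12+O_\prec(N^{-1/2}))$. So, as long as $\delta_\ell\ge m/4$, Theorem 3.2(i) yields
$$\Delta\delta\prec1,\qquad\mathbb E_\ell\Delta\delta=-\omega+O_\prec(m^{-1/2}).$$
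Azuma's inequality for the stopped process proves (a).

Iterate (a) until $\delta_\ell<m_*$. The dimensions decrease geometrically, so the errors add up to $O_\prec(\sqrt m)$. For (b) it remains to show that $\nu\prec m_*$ when $\delta<m_*$.

We use the small-ball argument of [14]. For a unit vector $x$, Hölder's inequality gives $\mathbb E(a_i\cdot x)_-\ge1/(4L)$. Thus $\mathcal C_n\ne\{0\}$ implies
$$\sup_{x\in\mathcal C,\,|x|=1}\ \sum_{i\le n}\big[\mathbb E(a_i\cdot x)_--(a_i\cdot x)_-\big]\ge\frac n{8L}.$$
By symmetrization, contraction and the convex order bound in Lemma 2.2, the supremum has mean at most $CL\sqrt{nm_*}$; the same holds for its positive part. For $n=\lceil L^5m_*\rceil$, the event therefore has probability at most $1/2$. Repeating this with $\lceil L\rceil$ disjoint groups of rows finishes the proof. ∎

### 3.2. Evaluation of the third order terms

For the rest of this section, fix $|s|\le L$ and take case (I) with $\mathcal C=\mathcal K$ and $\eta=-(s/N)(1,\dots,1)$. Then
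$$\nu>M\quad\Longrightarrow\quad N\operatorname{val}(A)\ge s.\tag{3.5}$$
Since $g_+\in\mathcal K$ w.h.p., we have $\Pi g=g_+$ w.h.p. Therefore $\delta_0=N/2+o(1)$ and $\tau_0^2=N/4+o(1)$. Set
$$\Gamma_0=\frac1\pi\sqrt{\frac2N}\Big(s+\frac{2\kappa}3\Big).$$

**Lemma 3.4.** *For $N^{0.99}\le\ell\le N-N^{0.99}$, the quantity (3.4) of the cone $\mathcal K_\ell$ satisfies $\Gamma=\Gamma_0+O_\prec(N^{-2/3})$.*

*Proof.* We show that vectors with a wrong empirical distribution do not survive $\ell$ constraints; compare [15].

Let $\theta=1-\ell/N$, $R=\sqrt{N/2}$, $x=\Pi_\ell g$ and $\xi^*=R\hat x$. By Lemma 3.3 and (2.4), both $\delta_\ell$ and $|x|^2$ equal $\theta R^2+O_\prec(\sqrt N)$. Since $g\cdot x=|x|^2$, there is a constant $C_0$ such that w.h.p.
$$\sqrt\theta\,g\cdot\xi^*\ge R(\theta R-L^{C_0}).$$

Let $\zeta=\sqrt\theta\,g+\sqrt{1-\theta}\,w$, where $w$ is an independent standard Gaussian vector. Let $\psi(u,t)$ be one of $\pm t$, $\pm(u^2-1)t$, $\pm ut^2$, $\pm t^3$, and put $\bar\psi=\mathbb E\psi(g_1,(\zeta_1)_+)$. When $\|g\|_\infty\le L$, the function
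$$\Lambda(\xi)=\frac1N\sum_j\big[\psi(g_j,\xi_j)+L^3\xi_j^2\big]$$
is convex and $L^CN^{-1/2}$-Lipschitz on $[0,L^2]^N$. Consider the compact convex set
$$\mathcal B=\Big\{\xi\in\mathcal K:\ |\xi|\le R,\ \ \sqrt\theta\,g\cdot\xi\ge R(\theta R-L^{C_0}),\ \ \Lambda(\xi)\le\bar\psi+\tfrac12L^3-N^{-1/5}\Big\}.$$
It depends only on $g$ and does not contain $0$.

We have $|\zeta_+|=R+O_\prec(1)$ and $\Lambda(\zeta_+)=\bar\psi+\frac12L^3+O_\prec(N^{-1/2})$. For $\xi\in\mathcal B$, put $\varrho=|\xi|/R$, and let $d$ be the distance between $\hat\xi$ and $\zeta_+/|\zeta_+|$. The Lipschitz bound shows that w.h.p. $(1-\varrho)+d\ge L^{-C}N^{-1/5}$ for all $\xi\in\mathcal B$. Furthermore,
$$\zeta\cdot\hat\xi\le|\zeta_+|\Big(1-\frac{d^2}2\Big),\qquad\sqrt\theta\,g\cdot\hat\xi\ge\frac{\theta R-L^{C_0}}\varrho\ge\theta R-L^{C_0}+\frac{\theta R}2(1-\varrho).$$
Subtracting, and using $\theta\ge N^{-0.01}$, we find that w.h.p.
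$$\sqrt{1-\theta}\,\sup_{\xi\in\mathcal B}w\cdot\hat\xi\le R(1-\theta-N^{-0.45}).$$
By (2.1), the cone generated by $\mathcal B$ has statistical dimension at most $(\ell-N^{0.55})/2+1$, w.h.p. in $g$. By Lemma 3.3(b), the first $\ell$ constraints reduce it to $\{0\}$ w.h.p.

Hence $\xi^*\notin\mathcal B$, and only the last condition in the definition of $\mathcal B$ can fail. Using $|\xi^*|^2=N/2$ and both signs of $\psi$, we obtain w.h.p.
$$\Big|\frac1N\sum_j\psi(g_j,\xi_j^*)-\bar\psi\Big|\le N^{-1/5}.$$

For $\psi=t,\ (u^2-1)t,\ ut^2,\ t^3$, Gaussian integration by parts gives $\sqrt{2\pi}\,\bar\psi=1,\ \theta,\ 2\sqrt\theta,\ 2$ respectively. Insert $x=\sqrt\theta\,\xi^*(1+O_\prec(N^{-0.49}))$ into (3.4). The result is
$$\Gamma=\frac2{\sqrt{\pi\theta N}}\cdot\frac{\sqrt\theta}{\sqrt{2\pi}}\Big(s+2\kappa\Big[1-\frac13-\frac13\Big]\Big)+O_\prec(\theta^{-1}N^{-7/10}),$$
and the main term is $\Gamma_0$. ∎

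*Proof of Theorem 1.2.* Let $\ell_1=\lfloor N-N^{0.99}\rfloor$, and set
$$\alpha_\ell=\delta_\ell+\ell(\tfrac12+\Gamma_0),\qquad\beta_\ell=\tau_\ell^2+\tfrac14(N-\ell).$$
For $\ell<\ell_1$ we have $\delta_\ell\ge N^{0.99}/3$ w.h.p., and Theorem 3.2(i) gives $\Delta\alpha,\Delta\beta\prec1$.

Put $\epsilon_\ell=N^{-1/2}$ for $\ell<N^{0.99}$, and $\epsilon_\ell=N^{-2/3}$ otherwise. Then $\Gamma-\Gamma_0\prec\epsilon_\ell$. This follows from $\|x\|_\infty\prec1$ in the first range and from Lemma 3.4 in the second.

Apply (3.3) with $F(t)=t$ and with $F(t)=(t-\delta_\ell)^2/\sqrt{\delta_\ell}$. This gives
$$\mathbb E_\ell\Delta\alpha\prec\epsilon_\ell,\qquad\mathbb E_\ell\big[\Delta(\tau^2)+2\Delta\delta+(\Delta\delta)^2\big]=-\tfrac12+O_\prec(\sqrt N\epsilon_\ell).$$
Since $\Delta\delta=\Delta\alpha-\frac12-\Gamma_0$, it follows that $\mathbb E_\ell[\Delta\beta+(\Delta\alpha)^2]\prec\sqrt N\epsilon_\ell$.

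Now sum (2.8) over $\ell<\ell_1$ with $\underline\beta=(N-\ell)/4$. With $Z$ an independent standard Gaussian variable,
$$\mathbb P\big(\alpha_{\ell_1}+\beta_{\ell_1}^{1/2}Z\le t\big)=\Phi\Big(\frac{t-N/2}{\sqrt{N/2}}\Big)+O_\prec(N^{-0.01}).$$
We have $\delta_{\ell_1},\beta_{\ell_1}\prec N^{0.99}$. Lemma 3.3(b), applied to $\mathcal K_{\ell_1}$, thus gives
$$\alpha_{\ell_1}+\beta_{\ell_1}^{1/2}Z=\nu/2+N\Gamma_0+O_\prec(N^{0.495}).$$
Together with (3.5), this shows that
$$\mathbb P(N\operatorname{val}(A)\ge s)\ge1-\Phi\Big(\frac2\pi\Big(s+\frac{2\kappa}3\Big)+\frac{M-N}{\sqrt{2N}}\Big)-O_\prec(N^{-1/200}).\tag{3.6}$$
Used at $s+1/N$, this is the required upper bound on the distribution function.

By the minimax theorem, $\operatorname{val}(-A^{\mathsf T})=-\operatorname{val}(A)$. Apply (3.6) to $-A^{\mathsf T}$, whose entries have third moment $-\kappa$, with $-sM/N$ in place of $s$. This gives the matching lower bound. The theorem follows for $|s|\le L/2$, and then for all $s$ by monotonicity. ∎

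## 4. Proofs of Theorem 1.3 and Corollary 1.4

In this section all constraints are equations.

### 4.1. Propagation of delocalization

Put $\rho(\mathcal C)=|\mu|/\sqrt\delta$ and $\gamma(\mathcal C)=\|\mu\|_4/|\mu|$.

**Lemma 4.1.** *Let $m=\delta(\mathcal C)\ge m_*$ and $\rho\ge1/L$. Then w.h.p., for all $\ell\le m/2$,*
$$\rho_\ell\ge\rho-L^Cm^{-1/4},\qquad\gamma_\ell\le\gamma+L^Cm^{-1/4}.$$

*Proof.* Let $\rho'=\rho-m^{-1/4}$ and $\gamma'=\gamma+L^Cm^{-1/4}$. Consider the convex cone
$$\mathcal C'=\{x\in\mathcal C:\ \rho'|x|\le\hat\mu\cdot x,\ \ \|x\|_4\le\gamma'\,\hat\mu\cdot x\}.$$
By (2.4) and $\hat\mu\cdot\Pi g=|\mu|+O_\prec(1)$, we have $\Pi g\in\mathcal C'$ w.h.p. if $C$ is large enough. So $\delta(\mathcal C')\ge m-1$.

Lemma 3.3(a), applied to both cones, gives $\delta_\ell-\delta_\ell'\prec\sqrt m$. Then $|\mu_\ell-\mu'_\ell|\prec m^{1/4}$ by (2.3). Since $\mathcal C'_\ell\subset\mathcal C'$,
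$$|\mu'_\ell|\ge\rho'\,\mathbb E|\Pi'_\ell g|\ge\rho'\big(\sqrt{\delta'_\ell}-1\big),\qquad\|\mu'_\ell\|_4\le\gamma'|\mu'_\ell| .$$
Both claims follow. ∎

Call a cone *regular* if $\rho\ge1/L$ and $\gamma\le L^{C_1}\delta^{-1/4}$. Here $C_1$ exceeds the constant in Lemma 4.1 by one.

### 4.2. Cancellation of the unmatched terms

Let $\sigma_*=m_*^2$ and $V(\mathcal C,t)=U_t(\delta,\tau^2+\sigma_*^2)$.

**Proposition 4.2.** *Let $\mathcal C$ be regular, $m=\delta(\mathcal C)\ge m_*$ and $q=\lfloor m/2\rfloor$. Then*
$$|\mathbb EV(\mathcal C_q,t-q)-V(\mathcal C,t)|\le L^Cm^{-1/2}\,\mathbf 1\big\{|t-m|\le L^C(\sqrt m+\sigma_*)\big\}+N^{-2}.$$

*Proof.* If the indicator vanishes, both terms are within $N^{-3}$ of $\mathbf 1\{t>m\}$, by Lemmas 2.1 and 3.3(a). It therefore suffices to prove the bound $O_\prec(m^{-1/2})$.

For $0\le\ell<q$, let $Y_\ell\sim\mathcal N(0,1/(m-\ell))$ and let $b_\ell$ be a copy of $a_{\ell+1}$. These variables and $w$ are independent of each other and of the data. Define, backwards in $\ell$,
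$$z_q=w,\qquad z_\ell=\frac{z_{\ell+1}+Y_\ell b_\ell}{\sqrt{1+Y_\ell^2}} .$$
Then $z_\ell=\sigma w+\sum_{i\ge\ell}c_ib_i$ with $|c_i|\le|Y_i|$. W.h.p., $|Y_i|\le Lm^{-1/2}$ and $\sigma^2\ge\exp(-\sum Y_i^2)\ge e^{-1}$.

Given their moduli, the $c_i$ have independent uniform signs. The index $i$ is unmatched in $\sum_ic_i^3\mathbb Eb_{ij}^3$, and Hoeffding's inequality bounds this sum by $L^5/m$ w.h.p. Power counting would only give $m^{-1/2}$. Since also $\sum c_i^4\le L^4/m$, every $z_\ell$ is admissible for every cone $\mathcal C_0,\dots,\mathcal C_q$.

Let $\bar f_\ell$ and $W_\ell$ be the mean and variance of $f_\ell(z_\ell)$ given the data. Set
$$\alpha_\ell=\ell+\bar f_\ell,\qquad\beta_\ell=W_\ell-2\bar f_\ell+\sigma_*^2 .$$
By Lemma 3.1,
$$\alpha_\ell=\ell+\delta_\ell+O_\prec(1),\qquad\beta_\ell=\tau_\ell^2+\sigma_*^2+O_\prec(\sqrt m),\tag{4.1}$$
and the errors vanish for $\ell=q$. By Lemmas 2.1 and 4.1, $\|\mu_\ell\|_4^4\prec m$ and $\beta_\ell\ge m/L^3$ w.h.p.

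Apply Theorem 3.2 to $\mathcal C_\ell$ with $z=z_{\ell+1}$ and $m'=m-\ell$. Then $z'$ has the law of $z_\ell$. We use $F(t)=t$ and $F(t)=(t-\bar f_\ell)^2/\sqrt m$.

By the first claim in (ii), the means of $f_\ell(z_{\ell+1})$ and $f_\ell(z_\ell)$ differ by $O_\prec(m^{-1/2})$, and their variances differ by $O_\prec(1)$. With part (i), this gives $\Delta\alpha,\Delta\beta\prec1$. Next, (3.2) gives
$$\mathbb E_\ell\Delta\alpha\prec m^{-1},\qquad\mathbb E_\ell\big[W_{\ell+1}+(\Delta\alpha-1)^2\big]=W_\ell-1+O_\prec(m^{-1/2}).$$
Since $\Delta\beta=\Delta W-2(\Delta\alpha-1)$, we get $\mathbb E_\ell[\Delta\beta+(\Delta\alpha)^2]\prec m^{-1/2}$.

By (2.8), each step changes $\mathbb EU_t(\alpha_\ell,\beta_\ell)$ by $O_\prec(m^{-3/2})$. There are $q\le m$ steps. By (4.1), $U_t(\alpha_0,\beta_0)=V(\mathcal C,t)+O_\prec(m^{-1/2})$ and $U_t(\alpha_q,\beta_q)=V(\mathcal C_q,t-q)$. ∎

### 4.3. Conclusion

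The last step is a self-improving estimate in the style of Bolthausen [4].

*Proof of Theorem 1.3.* We may assume $\delta\ge m_*$, since otherwise the claim is trivial. Set $\ell_0=0$, $m_r=\delta(\mathcal C_{\ell_r})$ and $\ell_{r+1}=\ell_r+\lfloor m_r/2\rfloor$. Stop at the first $r$ with $m_r<m_*$.

By Lemma 3.3(a), w.h.p. each $m_r$ is within a factor $2$ of $d_r=2^{-r}\delta$. By (1.2), initially $\rho\ge L^{-1/2}$ and $\gamma\le L\delta^{-1/4}$. The losses in Lemma 4.1 form a geometric series. So for large $C_*$, w.h.p. all the cones $\mathcal C_{\ell_r}$ are regular.

For the last cone, Lemma 3.3(b) gives $\nu-\ell_r\prec m_*$. Hence the conditional probability of $\{\nu+\sigma_*Z\le t\}$ differs from $V(\mathcal C_{\ell_r},t-\ell_r)$ by at most
$$L^Cm_*^{-1}\mathbf 1\{|t-\ell_r-m_r|\le L^C\sigma_*\}+N^{-2}.$$

Define
$$\mathsf d=\sup_t|\mathbb P(\nu+\sigma_*Z\le t)-V(\mathcal C,t)|.$$
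For $b\ge\sigma_*$,
$$\mathbb P(|\nu-t|\le b)\le2\,\mathbb P(|\nu+\sigma_*Z-t|\le2b)\le Cb/\tau+4\mathsf d .$$
Also $\nu=\ell_r+m_r+O_\prec(\sqrt{m_r}+m_*)$ by Lemma 3.3(b). These two facts bound the expectations of all the indicators. Summing Proposition 4.2 over $r$, and adding the last step, we obtain
$$\mathsf d\le L^C\sum_{r:\,d_r\ge m_*/2}d_r^{-1/2}\Big(\frac{\sqrt{d_r}+\sigma_*}\tau+\mathsf d\Big)+\frac{L^C}{m_*}\Big(\frac{\sigma_*}\tau+\mathsf d\Big)+\frac1N .$$
Choose $C_*$ so large that the coefficient of $\mathsf d$ on the right is at most $1/2$. Then $\mathsf d\prec\sigma_*/\tau$.

Removing $\sigma_*Z$, and replacing $\tau^2+\sigma_*^2$ by $\tau^2$, costs another $O_\prec(\sigma_*/\tau)$. Finally $\tau^2\ge\delta/L$ by Lemma 2.1 and (1.2), and $\sigma_*$ is a power of $\log N$. ∎

*Proof of Corollary 1.4.* After changing the signs of some columns, we may assume $x_0\ge0$. Let $I$ be its support. The descent cone is
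$$\mathcal C=\Big\{x:\sum_{j\in I}x_j+\sum_{j\notin I}|x_j|\le0\Big\}.$$
In the nonnegative problem one adds the condition $x_j\ge0$ for $j\notin I$. It suffices to check (1.2) and $\delta\ge c'k$, and to apply Theorem 1.3 to both ensembles.

Let $g_j^\circ=|g_j|$ in the first problem and $g_j^\circ=(g_j)_+$ in the second. Projecting onto the polar cone shows that $x=\Pi g$ satisfies $x_j=g_j-\lambda$ on $I$ and $|x_j|=(g_j^\circ-\lambda)_+$ off $I$. Here $\lambda\ge0$ minimizes $|x|^2$. Thus $\lambda\le\|g\|_\infty$ and
$$k\lambda\ge\sum_{j\in I}g_j+\sum_{j\notin I}(g_j^\circ-\lambda).$$
Taking expectations gives $\mathbb E\lambda\ge c/\sqrt{2\pi}$. So $\delta\ge|\mu|^2\ge c^2k/(2\pi)$.

On the other hand, $\|x\|_\infty\le2\|g\|_\infty$, and $\|x\|_1\le2k\|x\|_\infty$ because $x\in\mathcal C$. Hence $\delta\le Ck\log N$ and $\|\mu\|_\infty^2\le C\log N$. This proves (1.2) with $K=2$. ∎

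## 5. The local law: Proofs of Lemma 3.1 and Theorem 3.2(i)

Unless stated otherwise, we condition on coefficients $(\sigma,c_i)$ satisfying (3.1). The coordinates $z_j$ are then independent, with densities $p_j$.

*Proof of Lemma 3.1.* Let $\mathcal M(\zeta)=\mathbb Ee^{\zeta z_j}$. Expanding in cumulants and using (3.1), we find $\log\mathcal M(\zeta)=\zeta^2/2+O_\prec(1/m)$ for $|\zeta|\le3L^2$. We also have $|\mathcal M(s+i\xi)|\le\mathcal M(s)e^{-\xi^2/8}$. Fourier inversion gives
$$p_j(s)=\frac1{2\pi}\int\mathcal M(s+i\xi)e^{-s(s+i\xi)}\,d\xi,$$
and $p_j'(s)+sp_j(s)$ is the same integral with an extra factor $-i\xi$. Splitting the integrals at $|\xi|=L^2$ yields
$$p_j(s)=\varphi(s)\big(1+O_\prec(m^{-1})\big),\qquad(\log p_j)'(s)=-s+O_\prec(m^{-1}),\qquad|s|\le2L^2.\tag{5.1}$$

By Hoeffding's inequality, $\mathbb P(|z_j|>2L^2)\le2e^{-2L^2}$. So on $[-L,L]$ both tails of $z_j$ are Gaussian up to a factor $1+O_\prec(1/m)$. In the quantile coupling, $z-g$ therefore has independent centered coordinates of size $O_\prec(1/m)$.

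By Lemma 2.2, $|\Pi z|\prec\sqrt m$, and $(z-g)\cdot\Pi z$ and $(z-g)\cdot\Pi g$ are $O_\prec(1)$. The claim follows from (2.2). ∎

### 5.1. Conditioning on the perturbed field

Let $y_*=L^3m^{-1/2}$. For $|y|\le y_*$ put
$$u=z+ya,\qquad x=\Pi z,\qquad x^y=\Pi u,\qquad B(y)=f(u)-f(z)-2y\,a\cdot x .$$
By (2.4) and Lemma 3.1, $f(z)=m+O_\prec(\sqrt m)$. By Lemma 2.2, $|x^y|\prec\sqrt m$.

Given $u$, the vector $x^y$ is fixed and the $a_j$ are still independent. The conditional law of $a_j$ has density proportional to $p_j(u_j-ya_j)$ with respect to its original law. By (5.1), this density equals $1+yu_ja_j+O_\prec(1/m)$. The conditional mean $\bar a_j$, variance and third cumulant of $a_j$ are therefore
$$yu_j+O_\prec(m^{-1}),\qquad1+y\kappa_ju_j+O_\prec(m^{-1}),\qquad\kappa_j+O_\prec(m^{-1/2}).\tag{5.2}$$

The vector $\bar a-yu/(1+y^2)$ has independent centered coordinates of size $O_\prec(1/m)$. By (2.1) and Lemma 2.2,
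$$\mathbb E[a\cdot x^y|u]=\frac{yf(u)}{1+y^2}+S(y),\qquad S(y):=\Big(\bar a-\frac{yu}{1+y^2}\Big)\cdot x^y\prec1.\tag{5.3}$$
By Hoeffding's inequality, $a\cdot x^y$ is w.h.p. within $L^2|x^y|$ of this mean. In particular $a\cdot x^y\prec\sqrt m$, and (2.2) gives
$$|x^y-x|^2\le B(y)\prec1,\qquad f(u)-f(z)\prec1.\tag{5.4}$$
Returning to (5.3), we conclude that w.h.p.
$$|a\cdot x^y-my|\le2L^2\sqrt m .\tag{5.5}$$

### 5.2. The local law

**Proposition 5.1.** *There is a function $\mathcal E(z)$ with $\mathbb E\mathcal E^2\prec1/m$ such that*
$$\sup_{|y|\le y_*}|B(y)-my^2|\le\mathcal E(z)+O_\prec(m^{-1/2}).$$

*Proof.* **Step 1: Concentration in $a$.** As a function of $a$, $B(y)$ is convex, with gradient $2y(x^y-x)$. By (5.4), the gradient has norm at most $\lambda=L^Cm^{-1/2}$ w.h.p.

Take the supremum of all tangent planes of slope at most $\lambda$. This function is convex and $\lambda$-Lipschitz, lies between $0$ and $B(y)$, and equals $B(y)$ w.h.p. Talagrand's inequality gives $B(y)-\mathbb E_aB(y)\prec m^{-1/2}$. A grid of mesh $N^{-10}$ makes this uniform in $y$.

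Since $\partial_y\mathbb E_aB=2\mathbb E_a[a\cdot x^y]$, it remains to show that
$$\big\|\mathbb E_a[a\cdot x^y]-my\big\|_{L^2}\prec1.\tag{5.6}$$
Indeed, we may then take $\mathcal E=2\int_{-y_*}^{y_*}|\mathbb E_a[a\cdot x^y]-my|\,dy$.

**Step 2: Reduction to a trace.** By the zero bias transformation [12], there are independent variables $a_j^*\in[-L,L]$ with $\mathbb Ea_j\psi(a_j)=\mathbb E\psi'(a_j^*)$ for Lipschitz $\psi$. With $\mathbf e_j$ the coordinate vectors,
$$\mathbb E_a[a\cdot x^y]=y\,\mathbb E_{a,a^*}Q\big(y(a^*-a)\big),\qquad Q(d):=\sum_jP_{jj}(u+d_j\mathbf e_j).$$
Let $d_*=2Ly_*$. It suffices to prove $\|Q(d)-m\|_{L^2}\prec\sqrt m$ for every random vector $d$ with $\|d\|_\infty\le d_*$ such that $w$ is independent of $(d,a,(b_i))$. Let $\Lambda\le N$ be the supremum of $\|Q(d)\|_{L^2}$ over such $d$.

**Step 3: A self-consistent bound.** Put $\xi_j=(\Pi(u+d_j\mathbf e_j))_j$, and regard $\xi$ as a function of $w$. Then $\operatorname{div}\xi=\sigma Q(d)$. Since $P^2\le P$, we also have $\|\nabla\xi\|_{\rm HS}^2\le Q(d)$.

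Let $\bar Q$ be the average of $Q((s,\dots,s))$ over $|s|\le d_*$. Since $P_{jj}\ge0$,
$$\|\xi-x^y\|_1\le2d_*\bar Q,\qquad\|\xi-x^y\|_\infty\le d_* .$$
Using (2.6), $\|\bar Q\|_{L^2}\le\Lambda$, and $\|w\|_\infty\le L$ w.h.p., we obtain
$$\|\sigma Q(d)-w\cdot x^y\|_{L^2}\le2Ld_*\Lambda+C\sqrt{m+\Lambda}.\tag{5.7}$$

To estimate $w\cdot x^y$, condition on $u$ again. The $w_j$ are then independent. From $\mathbb E[w_j|z_j]=-\sigma(\log p_j)'(z_j)$ and (5.1), we get
$$\mathbb E[w_j|u_j]=\sigma u_j+O_\prec(m^{-1/2}).$$
The error terms here are independent and centered. Lemma 2.2, and Hoeffding's inequality after truncating $w_j$ at $L$, give
$$w\cdot x^y=\sigma f(u)+O_\prec(\sqrt m)=\sigma m+O_\prec(\sqrt m).$$
Since $Ld_*\prec m^{-1/2}$, (5.7) first gives $\Lambda\le2m$ and then $\|Q(d)-m\|_{L^2}\prec\sqrt m$. This proves (5.6). ∎

*Proof of Theorem 3.2(i).* Let $\chi(y)=f(u+y\eta)$. The polar of $\mathcal C^a$ is the closure of $\mathcal C^\circ+\mathbb Ra$ in case (E), and of $\mathcal C^\circ-\mathbb R_+(a+\eta)$ in case (I). So by (2.1), $f^a(z)$ is the infimum of the convex function $\chi$ over $\mathbb R$ or over $\mathbb R_+$.

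Since $|a||\eta|\le L^2$, for $|y|\le y_*$ we have
$$\chi(y)=f(u)+O_\prec(m^{-1/2}),\qquad\chi'(y)=2(a+\eta)\cdot x^y+O_\prec(m^{-1/2}).\tag{5.8}$$
By (5.5), w.h.p. $\chi'(y_*)>0>\chi'(-y_*)$. Thus $y$ may be restricted to $\mathcal Y=[-y_*,y_*]$ in case (E), and to $\mathcal Y=[0,y_*]$ in case (I). It follows that
$$f(z)-f^a(z)=\max_{y\in\mathcal Y}\big[-2y\,a\cdot x-B(y)\big]+O_\prec(m^{-1/2})\prec1.$$
By Proposition 5.1, the maximum is within $\mathcal E+O_\prec(m^{-1/2})$ of $h(a\cdot x)/m$. Since $a\cdot(x-\Pi g)\prec1$, the bound on $\mathcal R$ follows.

These estimates remain valid after averaging over $(\sigma,c_i)$. Together with Lemma 3.1 and $\operatorname{Var}f(z)\prec m$, they give
$$\operatorname{Var}(f^a(z)|a)-\operatorname{Var}f(z)=-\frac2m\operatorname{Cov}\big(h(a\cdot\Pi g),f(g)\,\big|\,a\big)+O_\prec(1).$$
By (2.5), the covariance equals
$$2\int_0^1\mathbb E\big[h'(a\cdot\Pi g)\ a\cdot P(g)\Pi g_s\,\big|\,a\big]\,ds .$$
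Both factors are $O_\prec(\sqrt m)$ by Hoeffding's inequality, because $a$ is independent of $(g,g_s)$. So the covariance is $O_\prec(m)$. ∎

## 6. The cumulant expansion: Proof of Theorem 3.2(ii) and (iii)

We keep the notation of Section 5. In case (I) we take $z=g$ and $m'=m$.

### 6.1. Expansion to third order

Integrating $(F\circ\chi)'$ from $0$ to a minimizer of $\chi$ gives, w.h.p.,
$$F(f(z))-F(f^a(z))=\int_{\mathcal Y}F'(\chi(y))\,\big(\operatorname{sgn}(y)\chi'(y)\big)_-\,dy .$$
Take expectations, use (5.8), and condition on $u$. With $\pm$ denoting the sign of $y$,
$$\mathbb EF(f(z))-\mathbb EF(f^a(z))=2\int_{\mathcal Y}\mathbb E\big[F'(f(u))H(y)\big]\,dy+O_\prec(m^{-1}),\tag{6.1}$$
where $H(y)=\mathbb E[(\pm(a+\eta)\cdot x^y)_-|u]$.

By (2.4), Lemma 3.1, (5.4) and the assumption on $\mu$, we have $\|x^y\|_4^4\prec m$. Hence also $\|x^y\|_3^3\prec m$. Put
$$r=|x|,\qquad S_2=\sum_j\kappa_jz_jx_j^2,\qquad S_3=\sum_j\kappa_jx_j^3 .$$
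Both sums are $O_\prec(m)$. By (5.4) and the Cauchy–Schwarz inequality, they change by $O_\prec(\sqrt m)$ if $(z,x)$ is replaced by $(u,x^y)$.

It follows from (5.2)–(5.4) that, given $u$, the variable $\pm(a+\eta)\cdot x^y$ is a sum of independent terms with

- mean $|y|r^2\pm(S(y)+\eta\cdot x)+O_\prec(m^{-1/2})$;
- variance $r^2+yS_2+O_\prec(1)$;
- third cumulant $\pm S_3+O_\prec(\sqrt m)$;
- centered fourth moments adding up to $O_\prec(m)$.

Apply Lemma 2.3. The mean $b$ and the standard deviation $\varsigma$ are within $O_\prec(1)$ of $|y|r^2$ and $r$. The second derivatives of $\varsigma\Psi(b/\varsigma)$ in $(b,\varsigma)$ are $O(1/\varsigma)$, so we may linearize. Writing $t=|y|\sqrt{m'}=|y|r+O_\prec(m^{-1/2})$, we get
$$H(y)=r\Psi(|y|r)\pm T(y)+O_\prec(m^{-1/2}),\tag{6.2}$$
where
$$T(y)=\Psi'(t)\big(S(y)+\eta\cdot x\big)+\frac{t\varphi(t)}m\Big(\frac{S_2}2-\frac{S_3}6\Big)\prec1 .$$

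Insert (6.2) into (6.1), and write
$$F'(f(u))=F'(f(z))+F''\cdot\big(2y\,a\cdot x+B(y)\big).$$
In the product with $T(y)$, the second summand contributes $O_\prec(1/m)$ to the integral.

In the product with $r\Psi(|y|r)$, which depends only on $z$, the term $a\cdot x$ averages to zero. By Proposition 5.1, $B(y)$ may then be replaced by $r^2y^2$, again at a total cost of $O_\prec(1/m)$. Evaluating the integrals by (2.7), we arrive at
$$\mathbb EF(f(z))-\mathbb EF(f^a(z))=\omega\,\mathbb EF'(f(z))+\frac\omega2F''+2\int_{\mathcal Y}\operatorname{sgn}(y)\,\mathbb E\big[F'(f(z))T(y)\big]\,dy+O_\prec(m^{-1}).\tag{6.3}$$

### 6.2. Equations

In case (E), the terms with $S_2$ and $S_3$ cancel between $y$ and $-y$. To treat $S(y)$, let
$$J(y)=\mathbb EF\big(f(u)/(1+y^2)\big).$$
Differentiating and using (5.3),
$$J'(y)=\frac2{1+y^2}\,\mathbb E\Big[F'\Big(\frac{f(u)}{1+y^2}\Big)S(y)\Big]=2\,\mathbb E\big[F'(f(z))S(y)\big]+O_\prec(m^{-1/2}).$$
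By homogeneity of $f$, we have $\mathbb EJ(Y)=\mathbb EF(f(z'))$. Since $J'\prec1$ on $\mathcal Y$ and $Y\in\mathcal Y$ w.h.p., the first claim in (ii) follows.

Moreover, $-\Psi'(t)=\mathbb P(Y>|y|)$. So the integral term in (6.3) equals, up to $O_\prec(1/m)$,
$$-\int\operatorname{sgn}(y)\,\mathbb P(Y>|y|)\,J'(y)\,dy=J(0)-\mathbb EJ(Y).$$
This proves (3.2).

### 6.3. Inequalities

In case (I) we have $p_j=\varphi$. The conditional density of $a_j$ is then proportional to $\exp(yu_ja_j-y^2a_j^2/2)$. Expanding it one order further than in (5.2) gives
$$\bar a_j-\frac{yu_j}{1+y^2}=\frac{y^2}2\kappa_j(g_j^2-1)+O_\prec(m^{-3/2}).$$
By (5.4) and the Cauchy–Schwarz inequality,
$$S(y)=\frac{t^2}{2m}\sum_j\kappa_j(g_j^2-1)x_j+O_\prec(\sqrt N/m).$$
Insert this into (6.3), with $dy=dt/\sqrt m$, and use
$$-\int_0^\infty\Psi'\,dt=\int_0^\infty t\varphi\,dt=\frac1{\sqrt{2\pi}},\qquad-\int_0^\infty t^2\Psi'\,dt=\frac2{3\sqrt{2\pi}} .$$
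The integral term becomes $\mathbb E[F'(f(g))\Gamma]+O_\prec(N^{1/2}m^{-3/2})$. This proves (3.3) and completes the proof of Theorem 3.2. ∎
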